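\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}

\title{Uniqueness of the vortex solution to the Ginzburg--Landau system in the unit ball in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every value of the parameter, the Ginzburg--Landau system in the unit ball of $\R^3$ with the identity as boundary value has exactly one solution, the degree-one vortex. No minimality, stability, symmetry or energy bound is assumed. This answers the three-dimensional version of Brezis' uniqueness question. The proof subtracts the boundary layer of the vortex from an arbitrary solution and applies a singular Pohozaev identity at a zero of the difference.
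\end{abstract}

\tableofcontents

\section{Introduction}

For $N\ge2$ and $\eps>0$, we look at maps from the unit ball $B^N$ into $\R^N$ which equal the identity on $\partial B^N$, and at their Ginzburg--Landau energy
\[
E_\eps[u]=\int_{B^N}\Big[\frac12|\nabla u|^2+\frac1{4\eps^2}(1-|u|^2)^2\Big]dx .
\]
The critical points of $E_\eps$ are the solutions of
\begin{equation}\label{GL}
-\Delta u=\frac1{\eps^2}(1-|u|^2)u\ \text{ in }B^N,\qquad u(x)=x\ \text{ on }\partial B^N .
\end{equation}
One of them is the \emph{vortex solution} $U_\eps(x)=f_\eps(|x|)\frac{x}{|x|}$, whose profile increases from $f_\eps(0)=0$ to $f_\eps(1)=1$; see \cite{INSZode}. Two questions have been asked about it: is it the only minimizer of $E_\eps$, and is it the only solution of \eqref{GL}? For large $\eps$ both have a positive answer, by convexity.

The first question goes back to Bethuel, Brezis and H\'elein \cite[Problem 10]{BBH} and to Brezis \cite{B99}. Local minimality was proved by Lieb and Loss \cite{LL} and Mironescu \cite{M95} for $N=2$, and by Ignat and Nguyen \cite{IN24} in higher dimensions. Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ18} obtained global minimality for $N\ge7$. Ignat, Nahon and Nguyen \cite{INN} obtained it among gradient fields for $4\le N\le6$, and conjectured the same for $N=2,3$. The question was recently settled for every $\eps$, by Chen, Liu, Wei and Yang \cite{CLWY} for $N=2$ and by Ignat and Nguyen \cite{IN26} for all $N\ge2$.

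These results leave room for other local minimizers and for saddle points, which are the subject of the second question. For $N=2$ it is Open Problem 2.1 in Brezis' list \cite{B23}. It was answered for small $\eps$ by Pacard and Rivi\`ere \cite{PR}, and for all $\eps$ by Deng, Li, Liu and Ma \cite{DLLM}; see also \cite{JS}. For $N=3$, we know of no published answer outside the range of large $\eps$.

\subsection{The main result}

We answer the second question in dimension three.

\begin{theorem}\label{main}
Let $N=3$. For every $\eps>0$, the vortex solution $U_\eps$ is the only weak solution of \eqref{GL} in $H^1(B^3,\R^3)$.
\end{theorem}

A minimizer exists and solves \eqref{GL}. Hence Theorem \ref{main} contains the case $N=3$ of \cite{IN26}, which we do not use, and the case $N=3$ of the conjecture in \cite{INN} for the standard potential. It also determines the long-time behavior of the gradient flow, which minimality does not.

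\begin{corollary}\label{flow}
Let $\eps>0$ and let $u_0\in H^1\cap L^\infty(B^3,\R^3)$ equal the identity on $\partial B^3$. The solution of $\partial_tu=\Delta u+\eps^{-2}(1-|u|^2)u$ with initial value $u_0$ and the same boundary value converges to $U_\eps$ in $C^2(\overline{B^3})$ as $t\to\infty$.
\end{corollary}

Our estimates are specific to $N=3$ and to the quartic potential. We make no claim for the general convex potentials of \cite{INN}.

\subsection{Ideas of the proof}

Rescale so that $\eps=1$ and the ball has radius $R=1/\eps$. Moving the vortex by a fixed distance changes the energy by an amount of order $R^{N-4}$. In dimension three, translations are thus almost neutral when $R$ is large, which suggests centering the argument at a zero of the unknown solution.

For entire solutions, Mironescu \cite{M96} divides by the profile $F$ of the entire vortex, centered at such a zero, and uses a Pohozaev identity with a singular weight. Millot and Pisante \cite{MP} carried this out in $\R^3$. The interior terms of this identity are non-negative. In a ball there is also a boundary term. Combined with the balance of forces on the boundary, it gives a negative contribution of order $a^2$, where $aR$ is the distance from the zero to the center. However, the vortex in the ball differs from the entire one by a boundary layer. If $F$ is kept, the identity is not sharp at $a=0$. If the profile of the ball is used instead, its layer is misplaced when $a\ne0$, and the resulting loss exceeds the gain.

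The two profiles were compared through their quotient in \cite{CLWY,IN26}. We use their \emph{difference}, and subtract it from the solution. The new map solves the Ginzburg--Landau system with a forcing term that contains no derivatives. Along each ray issuing from the zero, the main part of this term is the gradient of a non-negative potential multiplied by a non-decreasing weight. It therefore has the right sign in the Pohozaev identity, however far the solution is from the vortex. What remains costs a multiple of $a^2$, which is smaller than the boundary gain as soon as $R^2\ge15$. The range $R^2\le15$ is covered by a Hardy inequality.

The final comparison involves explicit constants. They are values of elementary closed formulas, collected in one table. They rest on a rational barrier for $F$; barriers of this type were used for the planar vortex in \cite{LZ}.

\section{Proof of the main result}

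\subsection{The radial profiles}

We set $R=1/\eps$ and $B=\{x\in\R^3:|x|<R\}$, and study
\begin{equation}\label{eq}
-\Delta u=(1-|u|^2)u\ \text{ in }B,\qquad u=x/R\ \text{ on }\partial B .
\end{equation}
Every $H^1$ solution is smooth in $\overline B$, and $|u|\le1$ by the maximum principle. Let $U=f(|x|)\frac x{|x|}$ be the vortex solution of \eqref{eq}, and let $U_\infty=F(|x|)\frac x{|x|}$ be the entire vortex. Both maps are smooth, and both profiles solve
\[
g''+\frac2rg'-\frac2{r^2}g+(1-g^2)g=0 .
\]
Moreover $F(0)=0$, $F'>0$ on $[0,\infty)$ and $F(\infty)=1$; see \cite{FG,INSZode}. We write
\[
t=r^2,\qquad z=1-F^2,\qquad y=\frac z{F^2},\qquad A=ty,\qquad k=\frac{rF'}F,
\]
so that $F^2=t/(t+A)$. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{F}
The following hold on $(0,\infty)$.
\begin{enumerate}
\item[(i)] $F^2\ge G^2:=\dfrac{t(t+8)}{t^2+10t+32}$, that is, $A\le\dfrac{2t+32}{t+8}$.
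\item[(ii)] $k$ decreases from $1$ to $0$, and $z\le k\le\frac{19}{15}z$. The function $A$ is non-increasing, $2\le A\le4$, and $r^qy$ is non-decreasing for $q=\frac{38}{15}$.
\item[(iii)] $tz\le\frac{16}7$ and $rz\le0.95$. In particular $tk\le2.9$ and $rk\le1.21$.
\item[(iv)] For all $r,\rho>0$,
\[
r\rho\,|F(r)^2-F(\rho)^2|\le1.6\,|r-\rho|\,F(r)\sqrt{1+2k(r)} .
\]
\end{enumerate}
\end{lemma}

The boundary layer is described by
\[
\psi=f-F,\qquad \mu=\frac\psi F,\qquad\beta=F(R),\qquad\psi_R=1-\beta,\qquad\mu_R=\frac{\psi_R}\beta .
\]

\begin{lemma}\label{layer}
The function $\mu$, and hence $\psi$, is positive and increasing on $(0,R]$. If $R^2\ge15$, then:
\begin{enumerate}
\item[(i)] $\psi_R\le1.2/R^2$, and $\psi(r)\le\psi_R\,r/R$ on $[0,R]$;
\item[(ii)] $\int_0^R\psi^2\frac{dr}r\le J(R)\psi_R^2$, where, with $\gamma=80/(80+R^4)$,
\[
J(R)=\gamma^2\,\frac{R^2+2}{2R^2}\log\Big(1+\frac{R^2}2\Big)+\frac{(1-\gamma)(1+3\gamma)}8;
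\]
\item[(iii)] $Rf'(R)\le K(R):=\big(1.7+1.2\sqrt{2R^2+1}\,\big)/R^2$.
\end{enumerate}
Both $J$ and $K$ are decreasing in this range.
\end{lemma}

\subsection{Small balls}

\begin{proposition}\label{small}
If $R^2\le15$, then $U$ is the only solution of \eqref{eq}.
\end{proposition}

\begin{proof}
Let $u$ be a solution and $\phi=u-U$. We have
\[
(|u|^2u-|U|^2U)\cdot\phi=f^2|\phi|^2+\big(|\phi|^2+\tfrac32U\cdot\phi\big)^2-\tfrac14(U\cdot\phi)^2\ge\tfrac34f^2|\phi|^2 .
\]
Testing the difference of the two equations with $\phi$ gives $\int|\nabla\phi|^2\le\int(1-\frac34f^2)|\phi|^2$.

With $t=|x|^2$, the function $\varphi=(15-t)/(10+t)$ is positive in $B$, and
\[
-\frac{\Delta\varphi}\varphi-\Big(1-\frac34G^2\Big)=\frac{t\,[(t-5)^2(t^2+31t+93)+95t+1675]}{4(t+10)^2(15-t)(t^2+10t+32)}\ge0 .
\]
Hence $\int|\nabla\phi|^2\ge\int(1-\frac34G^2)|\phi|^2$. As $f>F\ge G$, it follows that $\phi=0$.
\end{proof}

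\subsection{A Pohozaev identity centered at a zero}

From now on $R^2\ge15$, so that $\psi_R\le0.08$, $\beta\ge0.92$ and $\mu_R\le0.087$. Let $u$ solve \eqref{eq}, and set
\[
\Psi=U-U_\infty,\qquad v=u-\Psi .
\]
With $M(w)=|w|^2I+2w\otimes w$, expanding the cubic term gives
\begin{equation}\label{v}
\begin{gathered}
-\Delta v=(1-|v|^2)v+\cE,\qquad\cE=-M(v)\Psi-M(\Psi)v+3F_0(F_0+\psi)\Psi .
\end{gathered}
\end{equation}
Here and below $F_0=F(|x|)$ and $\psi=\psi(|x|)$. Since $v=\beta x/R$ on $\partial B$, the map $v$ has a zero $x_0\in B$. Put $a=|x_0|/R$.

\begin{lemma}\label{green}
We have $14.3\,a\le R^2(1-a^2)$. In particular $a/R\le0.165$.
\end{lemma}

\begin{proof}
As $|\Delta u|\le2/(3\sqrt3)$, we have $|u-x/R|\le(R^2-|x|^2)/(9\sqrt3)$. Also $|u(x_0)|=|\Psi(x_0)|\le\psi_Ra$. Thus $9\sqrt3\,\beta a\le R^2(1-a^2)$. The last claim follows from $a(1-a^2)\le2/(3\sqrt3)$.
\end{proof}

We use polar coordinates $x=x_0+r\omega$, and write $\langle\cdot\rangle$ for the average over $\omega\in\mathbb S^2$. The ray of direction $\omega$ has length $L=R\ell$ and leaves $B$ at the point $R\nu$. Let
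\[
m=-\frac{x_0\cdot\omega}R,\qquad c=\omega\cdot\nu,\qquad s=\sqrt{1-c^2}.
\]
Then $m$ is uniformly distributed in $[-a,a]$, and
\begin{equation}\label{geom}
s^2=a^2-m^2,\qquad\ell=c+m,\qquad\ell c=1-\frac{x_0\cdot\nu}R=\frac{\ell^2+1-a^2}2,\qquad\ell s\le a .
\end{equation}
The area element of $\partial B$ is $dS=L^2d\omega/c$. Pairing $m$ with $-m$, we find
\begin{equation}\label{avg}
\langle\ell^2\rangle=1-\tfrac13a^2,\qquad\langle\ell s^2/c\rangle=\langle s^2\rangle=\tfrac23a^2 .
\end{equation}
We call a ray \emph{short} if $\ell\le1$ and \emph{long} if $\ell>1$.

Unless another argument is shown, $F$ and $k$ are evaluated at $r=|x-x_0|$. Define
\[
Z=\frac vF,\qquad\sigma=|Z|^2-1,\qquad W=\frac{\beta^2}{F(L)^2}.
\]
Thus $Z=\sqrt W\nu$ at the end of each ray. We have $W\ge1$ on short rays and $\beta^2\le W\le1$ on long rays. On $\partial B$ we write $\partial_\nu v=p\nu+\tau$ with $\tau\perp\nu$.

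\begin{lemma}\label{poho}
We have $\cG+\cI=\cB$, where
\begin{align*}
\cG&=\Big\langle\int_0^L\Big[(1+2k)|Z_r|^2+\frac{1+k}2F^2\sigma^2\Big]r\,dr\Big\rangle,\qquad
\cI=\Big\langle\int_0^L\frac{r^2}F\,\cE\cdot Z_r\,dr\Big\rangle,\\
2\cB&=\frac1{4\pi}\int_{\partial B}\Big\{c\Big[\frac{2\beta^2}{R^2}-\frac{2\beta^2}{L^2}+\frac{(F^2-\beta^2)^2}2-\frac{\beta^2k^2}{L^2}-p^2-|\tau|^2\Big]\\
&\hspace{6cm}+\frac{2\beta k}Lp-\frac{2\beta}R\,\omega\cdot\tau\Big\}\frac{dS}{F^2}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{v}, $-\Delta Z-\frac{2k}rZ_r=\frac2{r^2}Z-F^2\sigma Z+\cE/F$. Multiplying by $Z_r$ gives
\begin{multline*}
\operatorname{div}\Big[\Big(\frac{|\nabla Z|^2}2-\frac{|Z|^2}{r^2}+\frac{F^2\sigma^2}4\Big)\omega-(\nabla Z)^TZ_r\Big]\\
=\frac{1+2k}r|Z_r|^2+\frac{1+k}{2r}F^2\sigma^2+\frac{\cE\cdot Z_r}F .
\end{multline*}
We integrate over $B$ minus a small ball around $x_0$. Since $v(x_0)=0$, the functions $Z$ and $Z_r$ are bounded, and $Z(x_0+r\,\cdot)$ tends in $C^1(\mathbb S^2)$ to a linear map $Z_0$. The flux through the small sphere therefore tends to $\int_{\mathbb S^2}(\frac12|\nabla Z_0|^2-|Z_0|^2)=0$. On $\partial B$ we insert $v=\beta\nu$ and $\nabla v=\frac\beta R(I-\nu\otimes\nu)+(p\nu+\tau)\otimes\nu$, and obtain the stated form of $\cB$.
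\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{flow}}

We distinguish three ranges of $R$. In each, $R_*$ is the lower endpoint, $\beta_*=1-1.2/R_*^2$ is a lower bound for $\beta$, and $a_*$ is the upper bound for $a$ given by Lemma \ref{green}. We fix $\theta=4/7$ and set
\[
T(a)=\frac1{90}+\frac{a^2}{150}+\frac{a^4}{840}+\frac{a^6}{315}.
\]
The constants used below are listed in the following table. The entries for $Y_*$ are rounded down, and those below it are rounded up.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|ccc}
&I&II&III\\ \hline
range of $R^2$&$[15,20]$&$[20,30]$&$[30,\infty)$\\
$a_*$&$1/\sqrt2$&$4/5$&$1$\\
$\beta_*$&0.92&0.94&0.96\\
$Y_*=\beta_*(\beta_*-\theta a_*)$&0.474&0.453&0.373\\ \hline
$K(R_*)$&0.559&0.470&0.370\\
$J(R_*)$&0.249&0.193&0.153\\
$H$, defined in \eqref{H}&0.267&0.287&0.473\\
$b_1=2H/3$&0.178&0.192&0.316\\
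$b_2=\theta^2K(R_*)^2/(3Y_*)$&0.072&0.054&0.040\\
$b_3=2.9^2/\big(3R_*^4(1-a_*^2/2)^2\big)$&0.023&0.016&0.013\\
$n_1=1.2\sqrt{1.92\,J(R_*)}/(\beta_*R_*)$&0.233&0.174&0.124\\
$n_2=0.6\,(2+7.8/R_*^2)\sqrt{T(a_*)}$&0.187&0.186&0.202\\ \hline
$b_1+b_2+b_3+\frac{36}{17}(n_1+n_2)^2$&0.647&0.537&0.595
\end{tabular}
\end{center}

Define $\Pi=0$ on short rays, and
\[
\Pi=L^2(1-\sqrt W)^2\,\psi_R\big(\beta+2F(L)+\tfrac32\psi_R\big)\quad\text{on long rays.}
\]
The two estimates below are proved in Sections \ref{sB} and \ref{sI}.

\begin{proposition}\label{PB}
We have $2\cB+2\langle\Pi\rangle\le\big(-\frac23+b_1+b_2+b_3\big)a^2$.
\end{proposition}

\begin{proposition}\label{PI}
We have $\cG+\cI+\langle\Pi\rangle\ge-\frac{18}{17}(n_1+n_2)^2a^2$. If $a=0$, then $\cG+\cI\ge\frac{17}{18}\langle\int_0^L|Z_r|^2r\,dr\rangle$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{small}, we may assume $R^2\ge15$. Lemma \ref{poho} and the two propositions give
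\[
\tfrac23a^2\le\Big(b_1+b_2+b_3+\tfrac{36}{17}(n_1+n_2)^2\Big)a^2\le0.647\,a^2 .
\]
Hence $a=0$. Then $\cB\le0$, and so $Z_r\equiv0$. The boundary condition gives $Z=x/|x|$. Thus $v=U_\infty$ and $u=U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
The maximum principle bounds the solution uniformly in time. By parabolic regularity, $\{u(t)\}_{t\ge1}$ is relatively compact in $C^2(\overline{B^3})$. Since $E_\eps$ is a strict Lyapunov function, every limit point as $t\to\infty$ solves \eqref{GL}. It equals $U_\eps$ by Theorem \ref{main}.
\end{proof}

\section{The boundary term}\label{sB}

We prove Proposition \ref{PB}. In this section $F$, $k$, $z$ and $y$ are evaluated at $L$ unless another argument is shown.

\medskip\noindent\underline{Step 1: Elimination of the normal derivative.}
Let $\lambda=\theta x_0/R$ and $\lambda_\nu=\lambda\cdot\nu=\theta(1-\ell c)$. The tangential part of $\lambda$ is $-\theta\ell$ times that of $\omega$. Multiplying \eqref{eq} by $\lambda\cdot\nabla u$ gives the balance of forces
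\begin{equation}\label{force}
\int_{\partial B}\Big[\lambda_\nu\big((p+\psi'(R))^2+|\tau|^2\big)+\frac2R\lambda\cdot\tau\Big]dS=0 .
\end{equation}
We subtract \eqref{force}, divided by $4\pi\beta$, from $2\cB$. The coefficient of $p^2$ and of $|\tau|^2$ becomes $-Y/\beta^2$, where
\[
Y=Wc+\beta\lambda_\nu=\beta\theta+c(W-\beta\theta\ell)\ge\beta\min(\theta,\beta-\theta a)\ge Y_* .
\]
Here we used $W\ge\beta^2$, $c\le1$ and $\ell\le1+a$. Maximizing pointwise in $p$ and $\tau$, we get
\begin{multline}\label{B1}
2\cB\le\Big\langle2W(\ell^2-1)+\frac12L^2F^2(W-1)^2+Wk^2\frac{s^2}{c^2}+\frac{\ell^2s^2(W-\theta\ell)^2}{cY}\Big\rangle\\
-\frac1{4\pi}\int_{\partial B}\frac{Wc\lambda_\nu}{\beta Y}P^2\,dS,\qquad\text{where }P=\psi'(R)+\frac{\beta k}{Lc}>0 .
\end{multline}
Both $L$ and $Lc$ are decreasing functions of $x_0\cdot\nu$, so $P$ is increasing in $x_0\cdot\nu$. We may therefore replace $P$ in \eqref{B1} by its value $P_0$ at $x_0\cdot\nu=0$, and $P_0\le\psi'(R)+\beta k(R)/R=f'(R)$. Since
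\[
\frac{Wc\lambda_\nu}{\beta Y}=\frac{\lambda_\nu}\beta-\frac{\lambda_\nu^2}Y\qquad\text{and}\qquad\int_{\partial B}\lambda_\nu\,dS=0,
\]
the last term of \eqref{B1} is at most $(Rf'(R))^2\theta^2a^2/(3Y_*)\le b_2a^2$.

\medskip\noindent\underline{Step 2: The term coming from $\tau$.}
Let $\bar W=\min(W,1)$ and $\bar Y=\bar Wc+\beta\lambda_\nu$. By the Cauchy--Schwarz inequality,
\[
\frac{(W-\theta\ell)^2}Y\le\frac{(\bar W-\theta\ell)^2}{\bar Y}+\frac{(W-1)_+}c .
\]
We claim that $\ell(\bar W-\theta\ell)^2/\bar Y\le H$, where
\begin{equation}\label{H}
H=\frac{0.186}{2\theta\sqrt{\beta_*\theta\sqrt{1-a_*^2}}}\ \text{ in ranges I and II},\qquad H=\frac4{27\beta_*\theta^2}\ \text{ in range III}.
\end{equation}
Put $w=\bar W-\theta\ell$. If $w\ge0$, then $\ell\le(1-w)/\theta$ and $\bar Y\ge\beta\theta+cw$. In ranges I and II we use $\bar Y\ge2\sqrt{\beta\theta cw}$, $c\ge\sqrt{1-a_*^2}$ and $(1-w)w^{3/2}\le0.186$. In range III we use $\bar Y\ge\beta\theta$ and $(1-w)w^2\le4/27$. If $w<0$, the ray is long and the quotient is at most $(1+a_*)(\theta(1+a_*)-\beta_*^2)^2/Y_*$. This is less than $0.07$, $0.09$ and $0.27$ in the three ranges, so the claim holds.

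By \eqref{avg}, we now have
\begin{equation}\label{B2}
2\cB+2\langle\Pi\rangle\le\big(-\tfrac23+b_1+b_2\big)a^2+\Big\langle-2(W-1)(1-\ell^2)+\frac12L^2F^2(W-1)^2+2\Pi+g\frac{s^2}{c^2}\Big\rangle,
\end{equation}
where $g=Wk^2+(W-1)_+\ell^2$ is a function of $\ell$. It remains to bound the last average by $b_3a^2$.

\medskip\noindent\underline{Step 3: Long rays.}
Since $(F^2)'\le5.8/r^3$ by Lemma \ref{F}(iii),
\[
L^2F^2(1-W)=L^2(F^2-\beta^2)\le2.9\,(\ell^2-1).
\]
As $F\ge\beta$, we also have
\[
\frac{2\Pi}{\frac12L^2F^2(1-W)^2}=\frac{4\psi_R(\beta+2F+\frac32\psi_R)}{(F+\beta)^2}\le3\mu_R+\frac32\mu_R^2\le0.28 .
\]
Because $1.28\cdot2.9<4$, the first three terms in the average in \eqref{B2} have a non-positive sum. For the fourth, $g\le2.9^2/(R^4\ell^4)$ and $\ell c\ge1-a^2/2$. Long rays have $m>0$, so the average of $s^2\mathbf 1_{\ell>1}$ is at most $a^2/3$. Their total contribution is thus at most $b_3a^2$.

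\medskip\noindent\underline{Step 4: Short rays.}
We show that their contribution is non-positive. We may assume $a>0$. Let $\hat g(\ell)=\int_\ell^1g$. By \eqref{geom},
\[
\frac{d\ell}{dm}=\frac\ell c,\qquad\frac d{dm}\frac{s^2}{c\ell}=\frac2\ell-\frac2c-\frac{s^2}{c^3}\le\frac2\ell-2 .
\]
We integrate by parts in $m$. There are no boundary terms, since $s=0$ at $m=-a$ and $\hat g(1)=0$. This gives
\[
\Big\langle\mathbf 1_{\ell<1}\,g\frac{s^2}{c^2}\Big\rangle\le\Big\langle\mathbf 1_{\ell<1}\,2\Big(\frac1\ell-1\Big)\hat g\Big\rangle .
\]
It is therefore enough to prove that, for $\ell<1$,
\begin{equation}\label{short}
\frac12L^2F^2(W-1)^2+2\Big(\frac1\ell-1\Big)\hat g\le2(W-1)(1-\ell^2).
\end{equation}

Let $d(r)=y(r)-y(R)$. Then $W-1=\beta^2d(L)$, and $r^2d(r)$ is non-increasing. Set
\[
Q=\frac{L^2z}4,\qquad\kappa=\frac1{L\,d(L)}\int_L^Rr\,k(r)\,(-y'(r))\,dr .
\]
Lemma \ref{F}(ii) and the inequality $2\ell\log(1/\ell)\le1-\ell^2$ give
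\[
d(L)\le y\,(1-\ell^q)\le y\,(1-\ell^2)\big(1+\tfrac4{15}\ell\big).
\]
The identity $k^2/F^2=-\frac12rky'$ and the monotonicity of $r^2d$ give
\[
\hat g\le(W-1)\big(\tfrac12\kappa\ell+\ell^2(1-\ell)\big).
\]
Hence \eqref{short} follows from
\begin{equation}\label{short2}
Q\Big(1+\frac4{15}\ell\Big)+\frac{\kappa/2+\ell(1-\ell)}{1+\ell}\le1 .
\end{equation}

We have $rk\le\min(r,1.21)$. Thus $\kappa\le1.21/L$ for $L\ge1.21$. For $L\le1.21$, an integration by parts and the monotonicity of $r^2d$ give $\kappa\le2-L/1.21$. These two bounds form a convex decreasing function $\kappa_1(L)$ with $\kappa_1(0)=2$. Also $Q\le\min(0.2375L,\frac47)$. It follows that
\begin{equation}\label{kQ}
\kappa+2.55\,Q\le2 .
\end{equation}
Indeed, on $[0,2.4]$ the convex function $\kappa_1(L)+0.61L$ is at most $2$ at both ends. For $L\ge2.4$ we have $\kappa_1+2.55\cdot\frac47<1.97$.

Finally, with $e=\frac4{15}Q$, the left side of \eqref{short2} equals
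\[
Q+3-e-(1-e)(1+\ell)-\frac{2-\kappa/2}{1+\ell}\le Q+3-e-2\sqrt{(1-e)(2-\kappa/2)} .
\]
This is at most $1$ provided that
\[
\kappa\le4-\frac{(2+\frac{11}{15}Q)^2}{2(1-\frac4{15}Q)} .
\]
The right side is concave in $Q$. It equals $2$ at $Q=0$ and exceeds $0.548$ at $Q=\frac47$, so it is at least $2-2.55Q$ in between. By \eqref{kQ}, inequality \eqref{short2} holds, and Proposition \ref{PB} is proved.\qed

\section{The forcing term}\label{sI}

We prove Proposition \ref{PI}. Fix a ray, so that $\nu$, $L$ and $W$ are constants. We call the part $r<Rm$ of the ray \emph{incoming} and the rest \emph{outgoing}. On the outgoing part, $|x|$ increases and the angle between $x$ and $\nu$ is at most $\pi/2$ and decreases. Hence the function
\[
\chi=0\ \text{ on the incoming part},\qquad\chi=\Psi\cdot\nu\ \text{ on the outgoing part}
\]
is non-negative and non-decreasing in $r$, with $\chi(L)=\psi_R$. Put
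\[
\Xi=\chi\nu,\qquad\delta=\Psi-\Xi,\qquad h=\max(1,\sqrt W),\qquad F_1=hF .
\]
Note that $\delta\perp\Xi$.

\medskip\noindent\underline{Step 1: The main part has a sign.}
We compare $\cE$ with
\[
\cE_0=-M(v)\Xi-M(\Xi)v+3F_1(F_1+\chi)\Xi .
\]
A direct computation gives $\frac{r^2}F\cE_0=-r^2F\chi\,\nabla P_1(Z)-r^2\chi^2\,\nabla P_2(Z)$, where
\[
P_1(Z)=(Z\cdot\nu)(|Z|^2-3h^2)+2h^3,\qquad P_2(Z)=\tfrac12|Z-h\nu|^2+(Z\cdot\nu-h)^2 .
\]
We have $P_2\ge0$, and $P_1\ge0$ when $|Z|\le2h$. For $|Z|>2h$, the gradient $\nabla P_1=(M(Z)-3h^2)\nu$ has norm at most $3\sigma$.

We replace $P_1$ by its positive part and integrate by parts in $r$. The weights $r^2F\chi$ and $r^2\chi^2$ are non-decreasing and vanish at $r=0$, so only the term at $r=L$ can be negative. There $Z=\sqrt W\nu$, and this term equals $-\Pi$. Therefore
\begin{equation}\label{mainpart}
\int_0^L\frac{r^2}F\cE_0\cdot Z_r\,dr\ge-\Pi-\int_0^L3r^2F\chi\,|\sigma|\,|Z_r|\,\mathbf 1_{|Z|>2}\,dr .
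\end{equation}

\medskip\noindent\underline{Step 2: The remainder.}
We write
\[
\cE-\cE_0=(3F^2-M(v))\delta-(M(\Psi)-M(\Xi))v+3F(\psi\Psi-\chi\Xi)+A_0\Psi-A_1\Xi,
\]
with $A_0=3(F_0-F)(F_0+F+\psi)$ and $A_1=3(F_1-F)(F_1+F+\chi)$.

On long rays $A_1=0$. On short rays, the concavity of $\log F$ and the triangle inequality give
\[
F\le F_1\le F(r+R-L)\le F_0,
\]
so $0\le A_1\le A_0$. In both cases, since $\delta\perp\Xi$ and $\psi\le\mu_RF_0$,
\[
|A_0\Psi-A_1\Xi|\le|A_0|\psi\le\frac3\beta\,\psi\,|F_0^2-F^2| .
\]
For the other terms we use $|v|\le F(1+\frac12|\sigma|)$ and the following operator and vector bounds:
\begin{align*}
\|3F^2-M(v)\|&\le2F^2+3F^2|\sigma|,\\
\|M(\Psi)-M(\Xi)\|&=2|\delta|^2+|\delta|\sqrt{4\psi^2-3|\delta|^2}\le3.06\,\psi|\delta|,\\
|\psi\Psi-\chi\Xi|&\le\tfrac{\sqrt5}2\,\psi|\delta| .
\end{align*}
The last one follows from $\chi(\psi-\chi)\le\frac12|\delta|^2$. Together with \eqref{mainpart}, these give
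\begin{equation}\label{I1}
\int_0^L\frac{r^2}F\cE\cdot Z_r\,dr\ge-\Pi-\int_0^Lr^2\big(E_1+E_2+E_3|\sigma|\big)|Z_r|\,dr,
\end{equation}
where
\begin{gather*}
E_1=\frac{3\psi\,|F_0^2-F^2|}{\beta F},\qquad E_2=(2+6.5\psi_R)|\delta|,\\
E_3=(3F+1.53\psi_R)|\delta|+3F\chi\mathbf 1_{|Z|>2}.
\end{gather*}

Let $\varrho=r/R$ and $\xi=\ell-\varrho$, so that $x/R=\nu-\xi\omega$ and $|x|^2/R^2=s^2+(\varrho-m)^2$. By Lemma \ref{layer}(i),
\begin{equation}\label{delta}
|\delta|\le\psi_R\,\xi s\ \text{ on the outgoing part},\qquad|\delta|\le\psi_R\frac{|x|}R\ \text{ on the incoming part.}
\end{equation}

\medskip\noindent\underline{Step 3: Absorption of $E_3$.}
We have $\varrho\xi s\le\ell^2s/4\le a/2$. On the incoming part $|x|^2/R^2\le a^2-\varrho^2$, so $\varrho|x|/R\le a^2/2$. Hence Lemma \ref{green} gives $r|\delta|\le0.6\,a/R\le0.1$. Also $r/F\le r+2$ and $|\delta|\le0.08$. Where $|Z|\le2$, we obtain
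\[
\frac{rE_3}F\le0.3+1.53\cdot0.08\cdot0.26<\frac13 .
\]
Where $|Z|>2$, the bound $|v|\le1.08$ gives $F<0.54$. Then $r\le1.29$, $k\ge z\ge0.7$ and $rE_3/F\le\frac13+0.31$. In both cases $(rE_3/F)^2\le\frac19(1+k)(1+2k)$, and so
\[
r^2E_3|\sigma||Z_r|\le\frac{1+k}2rF^2\sigma^2+\frac{1+2k}{18}r|Z_r|^2 .
\]
Inserting this into \eqref{I1} yields
\begin{equation}\label{I2}
\cG+\cI+\langle\Pi\rangle\ge\Big\langle\int_0^L\Big[\frac{17}{18}(1+2k)r|Z_r|^2-r^2(E_1+E_2)|Z_r|\Big]dr\Big\rangle .
\end{equation}
If $a=0$, then $\Pi=E_1=E_2=0$, which proves the second claim of the proposition. In general, the inequalities of Young and Minkowski bound the right side of \eqref{I2} from below by $-\frac{18}{17}(N_1+N_2)^2$, where
\[
N_i^2=\frac14\Big\langle\int_0^L\frac{r^3E_i^2}{1+2k}\,dr\Big\rangle .
\]

\medskip\noindent\underline{Step 4: Bound for $N_1$.}
Since $r^3dr\,d\omega=r\,dx$, Lemma \ref{F}(iv) gives
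\[
N_1^2\le\frac{9\cdot1.6^2}{4\beta^2}\,\frac1{4\pi}\int_B\frac{\psi^2}{|x|^2}\,\frac{(r-|x|)^2}r\,dx .
\]
For $x_0\ne0$, the mean of $(r-\rho)^2/r$ over the sphere $|x|=\rho$ is
\[
\frac1{2\rho|x_0|}\int_{|\rho-|x_0||}^{\rho+|x_0|}(r-\rho)^2\,dr\le\frac{|x_0|^2}{3\rho}.
\]
By Lemma \ref{layer}, $N_1^2\le1.92\,\beta^{-2}R^2\psi_R^2J(R)\,a^2\le n_1^2a^2$.

\medskip\noindent\underline{Step 5: Bound for $N_2$.}
On the incoming part $\xi\ge c$, so $|x|^2/R^2\le\xi^2s^2+s^4+(\varrho-m)^2$. By \eqref{delta},
\[
\frac1{\psi_R^2}\Big\langle\int_0^\ell\varrho^3|\delta|^2d\varrho\Big\rangle\le\frac{\langle s^2\ell^6\rangle}{60}+\Big\langle\mathbf 1_{m>0}\Big(\frac{s^4m^4}4+\frac{m^6}{60}\Big)\Big\rangle .
\]
The last average equals $a^8/315+a^6/840$. With $b=1-a^2$, the part of $\ell^6$ which is even in $m$ is $b^3+18b^2m^2+48bm^4+32m^6$. Hence
\[
\langle s^2\ell^6\rangle=a^2\Big(\frac23+\frac25a^2-\frac2{35}a^4+\frac2{315}a^6\Big)\le a^2\Big(\frac23+\frac25a^2\Big).
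\]
It follows that $N_2^2\le\frac14(2+6.5\psi_R)^2(R^2\psi_R)^2\,T(a)\,a^2\le n_2^2a^2$. This completes the proof of Proposition \ref{PI}.\qed

\appendix
\section{Estimates for the radial profiles}\label{app}

A dot denotes the operator $r\,d/dr$. The equation for $F$ reads
\begin{equation}\label{ric}
\dot k=2-k-k^2-tz,\qquad\dot z=-2kF^2,
\end{equation}
and $k=1-t/5+O(t^2)$ near the origin.

\begin{proof}[Proof of Lemma \ref{F}]
\underline{Proof of (i):} One computes
\[
G''+\frac2rG'-\frac2{r^2}G+(1-G^2)G=\frac{2G\,[5t^4+16(3t^3-3t^2-48t+128)]}{(t+8)^2(t^2+10t+32)^2}.
\]
The cubic in parentheses attains its minimum over $t\ge0$ at $t=8/3$, where it is positive. Thus $(r^2F^2(G/F)')'\ge r^2FG(G^2-F^2)$. The ratio $G/F$ is smooth at the origin and tends to $1$ at infinity, so $G\le F$ by the maximum principle.

\medskip\noindent\underline{Proof of (ii):} Differentiating \eqref{ric} gives
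\begin{equation}\label{kk}
\ddot k+(1+2k)\dot k=2t\big(F^2(1+k)-1\big).
\end{equation}
Suppose that $\dot k$ has a first zero $r_1>0$. At $r_1$, the function $F^2(1+k)$ is at least $1$ and has positive derivative. It increases as long as $\dot k\ge0$. By \eqref{kk}, $\dot k>0$ on $(r_1,\infty)$, which is impossible because $F$ is bounded. So $k$ decreases, and its limit is $0$.

Let $\eta=k/z$, so that $\eta(0)=1$ and $\dot A=2(1-\eta)A$. At a critical point of $\eta$ we have $\dot k=-2k(\eta-k)$. There, \eqref{ric} and \eqref{kk} give
\[
\tfrac12z\ddot\eta=(2-2k+3k^2)(\eta-1)-3k(1-k)^2 .
\]
Now $2-2k+3k^2\ge\frac53$ and $0\le3k(1-k)^2\le\frac49$. Hence $\eta$ has no local maximum above $\frac{19}{15}$ and no local minimum below $1$.

If $\eta(r_1)>\frac{19}{15}$, then $\eta\ge\eta(r_1)$ on $[r_1,\infty)$. This forces $A\to0$ and $\dot k\to2$, a contradiction. If $\eta(r_1)<1$, then similarly $A\to\infty$, contrary to (i). Thus $1\le\eta\le\frac{19}{15}$, which gives the monotonicity of $A$ and of $r^qy$. By \eqref{ric}, $\dot k\to2-A(\infty)$, so $A(\infty)=2$.

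\medskip\noindent\underline{Proof of (iii):} By (i),
\[
\frac1{tz}=\frac1A+\frac1t\ge\frac12-\frac4{t+16}+\frac1t\ge\frac7{16}.
\]
For $t\ge2$ we have $A\le3.6$ and $rz\le\sqrt A/2<0.95$. For $t\le2$ we have $rz\le4r/(t+4)<0.95$.

\medskip\noindent\underline{Proof of (iv):} For $t\ge2$ we have $rzF^2=\sqrt{Az(1-z)^3}\le0.62$, and for $t\le2$ we have $rzF^2\le r/4$. Therefore $r^2(F^2)'\le q\,rzF^2\le1.6$, and
\[
r\rho\,|F(r)^2-F(\rho)^2|\le1.6\,|r-\rho| .
\]
This suffices if $F(r)^2\ge\frac12$, since then $F^2(1+2k)\ge F^2(3-2F^2)\ge1$ at $r$.

Assume now $F(r)^2<\frac12$, so that $1+2k(r)\ge2$. If $\rho<r$, we use instead that $r^2(F^2)'\le0.95\,qF^2$. On $[\rho,r]$ this is less than $1.6\sqrt2\,F(r)$, and the claim follows.

If $\rho>r$, set $X=r/\rho$ and evaluate $F,z,y,k,A$ at $r$. By (ii), $y(\rho)\ge yX^q$. Hence
\[
\frac{r\rho\,(F(\rho)^2-F^2)}{(\rho-r)F\sqrt{1+2k}}\le\sqrt{\frac{Ay}{1+3y}}\;\frac{1-X^q}{(1-X)(1+yX^q)}\le\frac2{\sqrt{3+j^3}}\;\frac{1+(q-1)jw}{1+w^3},
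\]
where $j=y^{-1/3}\le1$ and $w=X/j$. Since $1+(q-1)w\le1.6(1+w^3)$ for $w\ge0$, the last fraction is at most $1+0.6j$. We conclude with the identity
\[
1.6^2(3+j^3)-4(1+0.6j)^2=0.16\,(1-j)^2(23+16j)\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{layer}]
The function $\mu$ is regular at the origin and solves
\begin{equation}\label{mu}
\ddot\mu+(1+2k)\dot\mu=t\,f(f+F)\,\mu .
\end{equation}
The coefficient on the right is positive and $\mu(R)>0$. Hence $\mu$ is positive and increasing, and $2F^2\le f(f+F)\le2$.

Let $\mu_1=80+t^2$. The inequality $\ddot\mu_1+(1+2k)\dot\mu_1\le2tF^2\mu_1$ is equivalent to $(10+4k)(t+A)\le80+t^2$. Since $k(t+A)\le\frac{19}{15}A$, it follows from $15.07A\le55+(t-5)^2$. This holds because $A\le4$, and $A\le3.6$ for $t\ge2$. By \eqref{mu}, the Wronskian $rF^2(\dot\mu\mu_1-\mu\dot\mu_1)$ is non-decreasing, so $\mu/\mu_1$ is non-decreasing. As $A(r)\ge A(R)\ge2$, we obtain
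\begin{equation}\label{psi}
\frac{\psi(r)}{\psi_R}\le\frac rR\sqrt{\frac{R^2+2}{t+2}}\;\frac{80+t^2}{80+R^4}\qquad\text{for }r\le R .
\end{equation}

Assume $R^2\ge15$. From $z(R)\le16/(7R^2)$ we get $\beta\ge0.92$ and $\psi_R=z(R)/(1+\beta)\le1.2/R^2$. The function $(80+t^2)/\sqrt{t+2}$ first decreases and then increases, and it is larger at $t=15$ than at $t=0$. So \eqref{psi} gives (i).

For (ii), we square \eqref{psi}, write its last factor as $\gamma+(1-\gamma)(r/R)^4$, and expand. We integrate the term in $\gamma^2$ exactly. In the other two terms we bound the product of the first two factors of \eqref{psi} by $1$.

For (iii), $S=\dot\mu/\mu$ satisfies $\dot S+S^2+S\le2t$ and $S=O(t^2)$ at the origin. The function $\sqrt{2t+1}-1$ satisfies the reverse inequality, so it bounds $S$ from above. Since $Rf'(R)=k(R)+\psi_RS(R)$, (iii) follows from (i) and Lemma \ref{F}(iii). The monotonicity of $J$ and $K$ is elementary; note that $\gamma<\frac13$.
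\end{proof}

\end{document}
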